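\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{Th}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
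\newcommand{\vN}{\mathbin{\bar\otimes}}

\begin{document}

\title{A robust self-test for a II$_1$ factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a nonlocal game that robustly self-tests an infinite-dimensional maximally entangled strategy among all commuting operator strategies. The proof goes through a correction procedure for almost flat connections on a Bruhat--Tits building.
\end{abstract}

\maketitle

\section{Introduction}

In a {\em nonlocal game}, two players receive questions $x,y$, drawn here uniformly and independently from a finite set, and return answers $a,b$ from another finite set. A fixed list of quadruples $(x,y,a,b)$ says when they lose. A {\em (commuting operator) strategy} consists of a Hilbert space $H$, a unit vector $\psi$, and projection valued measures (PVMs for short) $(A^x_a)_a$ and $(B^y_b)_b$ on $H$ such that every $A^x_a$ commutes with every $B^y_b$. The players answer $(a,b)$ with probability $\|A^x_aB^y_b\psi\|^2$. We write $\cA$ and $\cB$ for the von Neumann algebras generated by the two families of PVMs.

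A family of PVMs in a tracial von Neumann algebra $M$ defines a strategy on $L^2(M)$, with $\psi=1$ and with the players multiplying on the left and on the right. For a matrix algebra, this is the usual maximally entangled strategy. A game {\em robustly self-tests} a strategy if every nearly optimal strategy is close to that one, once each player has added a private ancilla. All the robust self-tests that we know of certify a strategy in which the players act on the two factors of a tensor product. The commuting operator model has many other strategies, and this raises the problem of whether any of them can be robustly self-tested. We show that the answer is yes.

\begin{Th}\label{thm:main}
There are a synchronous game with four answers, a II$_1$ factor $M$ generated by PVMs $(e^x_a)_a$ whose strategy on $L^2(M)$ never loses, and constants $C,\eps_0>0$, with the following property. Let $(H,\psi,A,B)$ be any strategy that loses with probability at most $\eps\le\eps_0$. Then there are PVMs
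\[
\tilde A^x_a\in\cA\vN B(\ell^2)\vN\CC,\qquad \tilde B^y_b\in\cB\vN\CC\vN B(\ell^2)
\]
and an isometry $\iota:L^2(M)\to H\otimes\ell^2\otimes\ell^2$ such that, for all $x,y,a,b$,
\begin{enumerate}
\item $\tilde A^x_a\,\iota(\xi)=\iota(e^x_a\xi)$ and $\tilde B^y_b\,\iota(\xi)=\iota(\xi e^y_b)$ for every $\xi\in L^2(M)$;
\item $\big\|\,\iota(e^x_ae^y_b)-A^x_aB^y_b\psi\otimes|0\rangle\otimes|0\rangle\,\big\|\le C\eps^{1/4}$.
\end{enumerate}
\end{Th}

Nothing is assumed about the state $\psi$ or the type of $\cA$ and $\cB$. One consequence is that winning with probability $1-\eps_0$ forces the particular factor $M$ to be present: if $\cA$ is semifinite, then $M$ embeds in a finite corner of $\cA\vN B(\ell^2)$, see Corollary~\ref{cor:embed}.

Self-testing goes back to Mayers and Yao \cite{MY}. Maximally entangled states of arbitrarily large finite dimension have robust self-tests of constant size \cite{MPS}. Coladangelo and Stark \cite{CS} found a correlation that requires an infinite-dimensional state, but it comes from a tensor product strategy and is a limit of finite-dimensional correlations. Games separating the commuting operator model from the tensor product model were constructed by Slofstra \cite{Slofstra}. Separations with a gap in the winning probability were obtained in \cite{MIP} and, explicitly, in \cite{GYZ}. These separations say what a good strategy cannot be, whereas Theorem~\ref{thm:main} says what it is.

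Paddock, Slofstra, Zhao and Zhou \cite{PSZZ} extended exact self-testing to the commuting operator model by requiring that all joint moments of the measurements be determined. The case $\eps=0$ of Theorem~\ref{thm:main} gives a self-test in their sense. Uniqueness of moments implies, by compactness, that each moment converges as $\eps\to0$. Our conclusion is stronger, as it produces an exact copy of the ideal strategy at a small distance in norm.

\subsection*{Relationship to stability of groups}

It is well known that robustness of a self-test is tied to {\em stability} of an associated group or algebra, that is, to the property that approximate representations are close to representations. See for instance \cite{dlS,Zhao}, where a spectral gap is also used to control the state. To apply this principle we need an infinite group that has property (T), has a suitable stability property in all tracial von Neumann algebras, and has only one relevant trace.

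We use the central extensions of lattices in $\Sp_8(\QQ_p)$ constructed by De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT}, following Deligne. Gohla and Thom \cite{GT} connected the stability of such lattices with high-dimensional expansion and with soficity. Recently Thom \cite{Thom} proved that $\mathrm{SL}_d(\mathbb Z)$ for $d\ge6$ and $\Sp_{2g}(\mathbb Z)$ for $g\ge5$ are flexibly stable in permutations, and Alekseev, Liu and Thom \cite{ALT} proved that non-hyperlinear groups exist. These two results concern finite sets and matrices, while the strategies in Theorem~\ref{thm:main} have no finite-dimensional approximations. We therefore prove the stability statement that we need directly, as Theorem~\ref{thm:stab}.

Its proof uses two properties of the links in the building, spectral expansion and the existence of small cones, as do the local-to-global theorems of \cite{KKL,EK}. Averaging over cones is due to Gromov \cite{Gromov}; see \cite{DD} for non-abelian coefficients. We also use the random spectral cut of Connes \cite{Connes}. Repeatedly decreasing an error is similar in spirit to the self-improvement step of \cite{LID}.

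\subsection*{Organization of the paper:}
Section~\ref{sec:game} introduces the group and the game, and identifies the algebra of the game. Section~\ref{sec:flat} proves the stability statement. Section~\ref{sec:proof} passes from strategies to approximate representations and back, proving Theorem~\ref{thm:main}.

\section{Lattices, traces, and games}\label{sec:game}

Fix a prime $p\equiv1\pmod 4$. It has to exceed an absolute constant, which is determined in Section~\ref{sec:flat}. We need two results about lattices. A {\em trace} on a group is a normalized positive definite class function.

\begin{theorem}[{\cite[Sec 5]{DGLT}}]\label{thm:Deligne}
There are a cocompact lattice $\Gamma_0<\Sp_8(\QQ_p)$ and a central extension $\tilde\Gamma_0$ of $\Gamma_0$ by a cyclic group $Z$ of order $p-1$, such that every finite index subgroup of $\tilde\Gamma_0$ contains the subgroup of index two in $Z$.
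\end{theorem}

\begin{theorem}[\cite{BBH}]\label{thm:char}
An extreme trace on a torsion-free lattice in $\Sp_8(\QQ_p)$ is either the indicator function of the identity or the normalized character of a finite-dimensional unitary representation.
\end{theorem}

Let $Z_0$ be the intersection of all finite index subgroups of $\tilde\Gamma_0$. It lies in $Z$ because $\Gamma_0$ is residually finite, and it has even order because $4$ divides $p-1$. Choose a finite index subgroup of $\tilde\Gamma_0$ that meets $Z$ in $Z_0$ and has torsion-free image $\Gamma$ in $\Gamma_0$. Dividing it by the squares in $Z_0$ gives a central extension
\[
1\longrightarrow\{1,\zeta\}\longrightarrow G\longrightarrow\Gamma\longrightarrow1
\]
in which $\zeta\neq1$ belongs to every finite index subgroup. Finitely generated linear groups are residually finite, so $\zeta$ acts trivially in every finite-dimensional representation of $G$. Both $\Gamma$ and $G$ are finitely presented and have property (T). (We refer to \cite{BHV} for property (T) and the basic facts on unitary representations.)

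Consider the $*$-algebras
\[
\cP=\CC[G]/(\zeta+1)\qquad\text{and}\qquad\cQ=M_2(\CC)^{\otimes3}\otimes\cP,
\]
and write $u_g$ for the image of $g\in G$. The algebra $\cP$ has a tracial state that vanishes on $u_g$ for $g\neq1,\zeta$. Its product with the normalized matrix trace is a tracial state $\tr$ on $\cQ$.

\begin{lemma}\label{lem:trace}
The only tracial state on $\cQ$ is $\tr$.
\end{lemma}

\begin{proof}
We must show that a trace $\theta$ on $G$ with $\theta(\zeta)=-1$ vanishes outside $\{1,\zeta\}$. In its GNS representation $\pi$ we have $\pi(\zeta)=-1$, so $\pi$ has no nonzero finite-dimensional subrepresentation. The same is then true of $\pi\otimes\bar\pi$, which contains the GNS representation of the trace $|\theta|^2$ on $\Gamma$. By property (T), $\Gamma$ has only countably many irreducible finite-dimensional unitary representations. By Theorem~\ref{thm:char} and Choquet's theorem, $|\theta|^2$ is therefore a countable convex combination of their normalized characters and the indicator function of the identity. None of these characters can occur, which proves the claim.
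\end{proof}

We let $M$ be the von Neumann algebra generated by $\cQ$ in the GNS representation of $\tr$. It is infinite-dimensional and has a unique normal tracial state, so it is a II$_1$ factor.

\medskip

The group $\Gamma$ acts freely, with finitely many orbits, on the simplices of the Bruhat--Tits building $\Delta$ of $\Sp_8(\QQ_p)$. Let $\Delta_0$ be a set of representatives for the orbits of vertices. Fix a finite set $S\subset G$ containing $1$, closed under inversion and under multiplication by $\zeta$, and large enough that
\begin{itemize}
\item[-] $S$ contains every $g$ for which a vertex of $g\Delta_0$ is adjacent to a vertex of $\Delta_0$;
\item[-] $G$ is presented by the generators $S$ and the relations $s\cdot t=st$ for $s,t,st\in S$.
\end{itemize}

Number the matrix factors of $\cQ$ by $k=0,1,2$. In the $k$th factor, let $X_k,Z_k$ be the Pauli matrices, $n_k=|0\rangle\langle1|$, and $p_k^\pm=(1\pm Z_k)/2$. For $k=1,2$ and $s,t\in S$, set
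\[
w_k(s)=n_ku_s+n_k^*u_s^*\qquad\text{and}\qquad w_k(s,t)=w_k(s)\,p_{3-k}^++w_k(t)\,p_{3-k}^-.
\]
These are {\em symmetries}, that is, self-adjoint unitaries. Note that $w_k(s,s)=w_k(s)$, $w_k(1)=X_k$ and $w_k(\zeta)=-X_k$. Multiplying out $4\times4$ matrices gives
\begin{equation}\label{eq:comm}
w_1(s,t)\text{ and }w_2(s',t')\text{ commute}\iff u_su_{t'}=u_{s'}u_t,
\end{equation}
and this computation is valid for any four unitaries in place of $u_s,u_t,u_{s'},u_{t'}$. Let $\Sigma_0$ consist of $Z_1$, $Z_2$ and all the $w_k(s,t)$, and put
\[
\Sigma=\{X_0,Z_0\}\cup\Sigma_0\cup\Sigma_0X_0\cup\Sigma_0Z_0.
\]

\begin{definition}\label{def:game}
The questions of our game are the commuting pairs $x=(w,w')$ in $\Sigma\times\Sigma$, and the answers are the pairs $a\in\{\pm1\}^2$. Put $e^x_a=\frac14(1+a_1w)(1+a_2w')$. The quadruple $(x,y,a,b)$ is losing if and only if $e^x_ae^y_b=0$ in $\cQ$.
\end{definition}

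The game is synchronous, as different answers to the same question lose. The strategy defined by the $e^x_a$ on $L^2(M)$ never loses. Following \cite{HMPS}, the {\em algebra of the game} is the unital $*$-algebra $\cG$ with self-adjoint generators $\hat e^x_a$ and relations
\begin{equation}\label{eq:rel}
(\hat e^x_a)^2=\hat e^x_a,\qquad\sum_a\hat e^x_a=1,\qquad\hat e^x_a\hat e^y_b=0\quad\text{for losing }(x,y,a,b).
\end{equation}

\begin{proposition}\label{prop:algebra}
The homomorphism $\cG\to\cQ$ taking $\hat e^x_a$ to $e^x_a$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $\cC_x\subset\cQ$ be the span of the $e^x_a$. If $e^x_a=0$ then $\hat e^x_a=0$, so $e^x_a\mapsto\hat e^x_a$ defines a unital $*$-homomorphism $c\mapsto\hat c$ on $\cC_x$. These homomorphisms agree on $\cC_x\cap\cC_y$. Indeed, if $\sum\alpha_ae^x_a=\sum\beta_be^y_b$, then $e^x_ae^y_b=0$ whenever $\alpha_a\ne\beta_b$, and so
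\[
\sum_a\alpha_a\hat e^x_a-\sum_b\beta_b\hat e^y_b=\sum_{a,b}(\alpha_a-\beta_b)\,\hat e^x_a\hat e^y_b=0.
\]
Hence every $w\in\Sigma$ has a well-defined lift $\hat w$, which is a symmetry. These lifts generate $\cG$. If $w$ and $w'$ commute, then so do their lifts, and $\widehat{ww'}=\hat w\hat w'$.

Anticommutation is handled by the Mermin--Peres square. Both sides of
\[
(X_1X_0)(Z_1Z_0)=-(X_1Z_0)(Z_1X_0)
\]
are, up to sign, products of two commuting elements of $\Sigma$. Lifting the identity and cancelling $\hat X_1\hat Z_1$ gives $\hat X_0\hat Z_0=-\hat Z_0\hat X_0$. If $w,w'\in\Sigma_0$ anticommute, then $wX_0$ and $w'Z_0$ commute, and it follows that $\hat w$ and $\hat w'$ anticommute.

The $\hat X_k,\hat Z_k$ thus satisfy the Pauli relations, and $\cG=M_2(\CC)^{\otimes3}\otimes\cP'$ where $\cP'$ is their commutant. The symmetry $\hat w_k(s)$ anticommutes with $\hat Z_k$ and commutes with the other two matrix factors. It is therefore of the form $n_kv_k(s)+n_k^*v_k(s)^*$ for a unitary $v_k(s)\in\cP'$, with $v_k(1)=1$ and $v_k(\zeta)=-1$. The elements
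\[
w_k(s,t)p^+_{3-k}=w_k(s)p^+_{3-k}\qquad\text{and}\qquad w_k(s,t)p^-_{3-k}=w_k(t)p^-_{3-k}
\]
can each be lifted through two questions, which shows that $\hat w_k(s,t)$ is given by the same formula as $w_k(s,t)$, with $v_k$ in place of $u$. By \eqref{eq:comm}, we get
\[
v_1(s)v_2(t')=v_2(s')v_1(t)\qquad\text{whenever }st'=s't.
\]
The case $t=t'=1$ gives $v_1=v_2$, and the case $t=1$ then gives the defining relations of $G$. So $u_s\mapsto v_1(s)$ defines a homomorphism $\cQ\to\cG$. Its image contains every $\hat w$, and its composite with $\cG\to\cQ$ is the identity.
\end{proof}

The relations \eqref{eq:rel} are preserved by reversing products. Hence $\cQ$ has a linear $*$-anti-automorphism $c\mapsto c^{\mathsf t}$ that fixes every $e^x_a$.

\section{Deducing stability from the geometry of the links}\label{sec:flat}

Let $(N,\tau)$ be a von Neumann algebra with a faithful normal tracial state. A {\em module} is a Hilbert space with a normal right action of $N$, and all maps between modules are bounded and $N$-linear. The endomorphisms of a module of finite von Neumann dimension carry a canonical finite trace $\Tr$; for the module $L^2(N)$ we recover $(N,\tau)$. For a map $T$ defined on such a module, put $\|T\|_2=\Tr(T^*T)^{1/2}$. This norm satisfies $\|PTP'\|_2\le\|P\|\|T\|_2\|P'\|$, and $\|T^*\|_2=\|T\|_2$ when both are defined.

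\begin{theorem}\label{thm:stab}
If $p$ is large enough, there is a constant $C$, independent of $(N,\tau)$, with the following property. Let $\phi(s)\in N$, for $s\in S$, be contractions with
\[
\phi(1)=1,\qquad\phi(\zeta s)=-\phi(s),\qquad\phi(s^{-1})=\phi(s)^*,
\]
and $\|\phi(s)\phi(t)-\phi(st)\|_2\le\delta$ whenever $s,t,st\in S$. Then there are a unitary representation $\pi$ of $G$ on a module $K$, with $\pi(\zeta)=-1$, and a contraction $V:L^2(N)\to K$ such that
\[
\|V^*V-1\|_2\le C\delta\qquad\text{and}\qquad\|\pi(s)V-V\phi(s)\|_2\le C\delta\quad(s\in S).
\]
\end{theorem}

We will regard $\phi$ as an almost flat connection on $\Delta$. The link of a vertex of middle type contains a large complete bipartite graph, and we replace the fibre at that vertex by the space of almost flat sections over this graph. The graphs at adjacent vertices sample one another very well, which makes the new connection much flatter than the old one.

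\medskip

We recall the local structure of $\Delta$, see e.g.~\cite{Garrett}. It is a contractible flag complex of dimension $4$. Its vertices have types $0,\dots,4$, which $\Gamma$ preserves. The link of a vertex of type $i$ is the join of the complexes of nonzero isotropic subspaces of the symplectic spaces $\FF_p^{2i}$ and $\FF_p^{8-2i}$. The neighbours of type $j$ are the subspaces of dimension $|i-j|$, in the first space if $j<i$ and in the second if $j>i$.

Call a vertex {\em inner} if its type is $1$, $2$ or $3$. For inner vertices, write $x\le y$ if they are equal, or adjacent with $x$ of smaller type. Let $L_x$ and $R_x$ be the sets of neighbours of $x$ of type $0$ and of type $4$. The join decomposition shows that, for $x\le y$,
\[
L_x\subset L_y,\qquad R_y\subset R_x,\qquad\text{and every $a\in L_x$ is adjacent to every $b\in R_y$.}
\]

A {\em random chamber} $(x_0,\dots,x_4)$, where $x_i$ has type $i$, is a chamber chosen uniformly modulo $\Gamma$. As $\Gamma$ acts freely, conditioning on a face leaves a uniformly random chamber of the link of that face. In particular, given two inner vertices $x\le y$ of the chamber, $x_0$ and $x_4$ are independent and uniform in $L_x$ and $R_y$. Also, given one inner vertex, the vertices of smaller type are independent of those of larger type. All averages over finite sets below are uniform.

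\begin{lemma}\label{lem:sample}
Let $1\le i\le j\le3$, let $y$ have type $j$, and let $x\le y$ be a random vertex of type $i$. For any function $F$ from $L_y$ to a Hilbert space, and any vector $F_0$ in that space,
\[
\EE_x\big\|\EE_{a\in L_x}F(a)-\EE_{a\in L_y}F(a)\big\|^2\le\frac2{p+1}\,\EE_{a\in L_y}\|F(a)-F_0\|^2.
\]
The same holds for the subsets $R_y\subset R_x$, with $x$ fixed and $y\ge x$ random.
\end{lemma}

\begin{proof}
We may assume $i<j$. Then $L_y$ is the set of Lagrangians in $\FF_p^{2j}$, and $L_x$ consists of those containing the subspace $x$ of dimension $j-i$.

Suppose $i=1$, and write $[m]=(p^m-1)/(p-1)$. We need the second eigenvalue of the walk that passes from a Lagrangian to a random hyperplane in it, and then to a random Lagrangian containing that hyperplane. Its matrix is $([j]I+\mathsf A)/((p+1)[j])$, where $\mathsf A$ is the adjacency matrix of the dual polar graph. The eigenvalues of $\mathsf A$ are $p[j-k]-[k]$ for $0\le k\le j$, by \cite[Thm 9.4.3]{BCN}. So the second eigenvalue of the walk is $2p[j-1]/((p+1)[j])\le2/(p+1)$.

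For $i=2$, the average over $L_x$ is the mean of the averages over $L_{x'}$ for $x'\le x$ of type $1$, and the bound follows by convexity. The last statement is the same one with the types reversed.
\end{proof}

Let $Y$ be the complex of flags of isotropic subspaces of dimension $1$, $2$ or $3$ in $\FF_p^8$. The inner neighbours of a vertex of type $0$ or $4$ span a copy of $Y$. We call one-dimensional subspaces {\em points}, and we allow paths to repeat vertices.

\begin{lemma}\label{lem:cone}
There are a vertex $o$ of $Y$ and paths $\gamma_v$ of length $5$ from $o$ to each vertex $v$ such that, for each edge $vw$, the loop formed by $\gamma_v$, $vw$ and $\gamma_w$ extends to a simplicial map from a disc with $33$ triangles.
\end{lemma}

\begin{proof}
Let $o$ be a point. For each $v$, choose a point $l_v\subset v$ and a point $m_v$ orthogonal to $o$ and $l_v$, and set
\[
\gamma_v=(o,\ o+m_v,\ m_v,\ m_v+l_v,\ l_v,\ v).
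\]
If $v\subset w$, then cyclically consecutive points of the pentagon $(o,m_v,l_v,l_w,m_w)$ are orthogonal. As $5<8$, some point is orthogonal to all five. Cone off the pentagon with this point. Taking spans maps the barycentric subdivision of the cone, which has $30$ triangles, to $Y$. The remaining loop $(l_v,v,w,l_w,l_v+l_w)$ consists of subspaces of $w$, and is filled by three triangles with apex $w$.
\end{proof}

For $t\in[\frac13,\frac23]$, let $f_t(s)=s^{-1/2}$ if $s>t$, and $f_t(s)=0$ if $0\le s\le t$. For any map $T$, the map $Tf_t(T^*T)=f_t(TT^*)T$ is a partial isometry. The next lemma is a variant of the joint distribution argument of \cite{Connes}.

\begin{lemma}\label{lem:cut}
Let $D,D'$ be positive contractions on a module of finite dimension, and let $t$ be uniform in $[\frac13,\frac23]$. Then, for an absolute constant $C$,
\[
\EE_t\|f_t(D)-f_t(D')\|_2^2\le C\,\|D-D'\|_2\big(\|D-D'\|_2+\|D-D^2\|_2\big).
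\]
\end{lemma}

\begin{proof}
Left multiplication by $D$ and right multiplication by $D'$ commute. Their joint spectral measure at the identity is a measure $\mu$ on $[0,1]^2$ with
\[
\|h(D)-h'(D')\|_2^2=\int|h(s)-h'(s')|^2\,d\mu(s,s')
\]
for all bounded Borel functions $h,h'$. If $t$ does not lie between $s$ and $s'$, then $|f_t(s)-f_t(s')|\le3|s-s'|$. If it does, then $|f_t(s)-f_t(s')|^2\le3$. The second case has probability at most $3|s-s'|$, and can occur only if $|s-s'|+s-s^2\ge t-t^2\ge\frac29$. Hence
\[
\EE_t|f_t(s)-f_t(s')|^2\le C\,|s-s'|\,(|s-s'|+s-s^2).
\]
Now integrate and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{definition}
A {\em connection} $U$ consists of modules $H_x$ of finite dimension, one for each vertex of $\Delta$, and contractions $U_{xy}:H_y\to H_x$ for adjacent vertices, with $U_{yx}=U_{xy}^*$. We put $U_{xx}=1$. These data are required to be equivariant: $G$ acts by unitaries $H_x\to H_{gx}$ intertwining the maps $U_{xy}$, and $\zeta$ acts by $-1$. The {\em energy} of $U$ is the following mean over a random chamber:
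\[
E(U)=\EE\sum_{0\le i,j,k\le4}\|U_{x_ix_j}U_{x_jx_k}-U_{x_ix_k}\|_2^2.
\]
\end{definition}

The terms with $i=k$ measure how far the $U_{xy}$ are from being unitary. The {\em holonomy} along a path is the product of the $U_{xy}$ along it.

\begin{proposition}\label{prop:improve}
There is an absolute constant $C$, in particular independent of $p$, with the following property. For every connection $U$, there are a connection $U'$ and equivariant contractions $V_x:H_x\to H'_x$ such that $E(U')\le Cp^{-1/2}E(U)$ and, for all $i,j$,
\[
\EE\|V_{x_i}^*V_{x_i}-1\|_2^2+\EE\|U'_{x_ix_j}V_{x_j}-V_{x_i}U_{x_ix_j}\|_2^2\le C\,E(U).
\]
\end{proposition}

\begin{proof}
Put $\eta=E(U)$ and $\lambda=p^{-1/2}$. In this proof $C$ denotes an absolute constant that may change from line to line. For maps $P,P'$ depending equivariantly on a chamber, write
\[
P\approx P'\ \text{ if }\ \EE\|P-P'\|_2^2\le C\eta,\qquad\quad P\simeq P'\ \text{ if }\ \EE\|P-P'\|_2^2\le C\lambda\eta.
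\]
All maps below have operator norm at most $C$, so both relations are compatible with products and adjoints. The letters $x\le y\le z$ stand for inner vertices of the random chamber, of arbitrary fixed types.

To bound $E(U')$, it is enough to show that each $U'_{x_ix_j}$ is unitary up to $\simeq$, and that each triangle commutes up to $\simeq$ for one ordering of its vertices. Given this, it is also enough to check the intertwining property of $V$ for one orientation of each edge. There are two steps.
\begin{itemize}
\item[step 1] Construct $U'$ and $V$ on the inner vertices, using Lemmas~\ref{lem:sample} and~\ref{lem:cut}.
\item[step 2] Extend them to all of $\Delta$, using Lemma~\ref{lem:cone}.
\end{itemize}

\smallskip
{\em Step 1.} Let $\mathcal L_x=\bigoplus_{a\in L_x}H_a$, with norm $\|\xi\|^2=\EE_a\|\xi_a\|^2$, and define $\mathcal R_x$ from $R_x$ in the same way. Consider the contractions
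\begin{align*}
I_x&:H_x\to\mathcal L_x,&(I_x\xi)_a&=U_{ax}\xi,\\
J_y&:H_y\to\mathcal R_y,&(J_y\xi)_b&=U_{by}\xi,\\
T_{yx}&:\mathcal L_x\to\mathcal R_y,&(T_{yx}\xi)_b&=\EE_{a\in L_x}U_{ba}\xi_a.
\end{align*}
A map given in this way by a kernel $k(b,a)$ has squared $2$-norm $\EE_{a,b}\|k(b,a)\|_2^2$. The kernel of $J_yU_{yx}I_x^*$ is $U_{by}U_{yx}U_{xa}$, and $I_x^*I_x=\EE_aU_{xa}U_{ax}$. So
\begin{equation}\label{eq:old}
T_{yx}\approx J_yU_{yx}I_x^*,\qquad I_x^*I_x\approx1,\qquad J_y^*J_y\approx1.
\end{equation}
Put $D_x=T_{xx}^*T_{xx}$ and $D'_y=T_{yy}T_{yy}^*$. Then $D_x\approx I_xI_x^*$ and $D'_y\approx J_yJ_y^*$, and therefore
\begin{equation}\label{eq:idem}
D_x^2\approx D_x,\qquad(D'_y)^2\approx D'_y.
\end{equation}

The gain comes from the following two estimates:
\begin{equation}\label{eq:gain}
\EE\|T_{zx}T_{yx}^*-T_{zy}T_{yy}^*\|_2^2\le C\lambda^2\eta,\qquad\EE\|T_{yx}^*T_{yx}-D_x\|_2^2\le C\lambda^2\eta.
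\end{equation}
For the first, condition on $y$ and $z$. For $a\in L_y$, let $K_{ya}:H_a\to\mathcal R_y$ be given by $(K_{ya}\xi)_b=U_{ba}\xi$, define $K_{za}$ likewise, and set $F(a)=K_{za}K_{ya}^*$. This function does not depend on $x$. Its averages over $L_x$ and $L_y$ are $T_{zx}T_{yx}^*$ and $T_{zy}T_{yy}^*$. We have $K_{yx_0}\approx J_yU_{yx_0}$, and similarly for $z$, so $F(x_0)\approx J_zU_{zy}J_y^*$. Lemma~\ref{lem:sample} with $F_0=J_zU_{zy}J_y^*$ gives the first estimate.

For the second, condition on $x$. For $b\in R_x$, let $F(b)$ be the endomorphism of $\mathcal L_x$ with kernel $U_{a'b}U_{ba}$. Its averages over $R_y$ and $R_x$ are $T_{yx}^*T_{yx}$ and $D_x$, and $F(x_4)\approx I_xI_x^*$. So Lemma~\ref{lem:sample} applies again.

Taking $z=y$ in the first estimate compares $T_{yx}T_{yx}^*$ with $D'_y$. Lemma~\ref{lem:cut}, together with \eqref{eq:idem}, \eqref{eq:gain} and the Cauchy--Schwarz inequality, now gives a single $t$ such that $f=f_t$ satisfies
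\[
f(T_{yx}^*T_{yx})\simeq f(D_x)\qquad\text{and}\qquad f(T_{yx}T_{yx}^*)\simeq f(D'_y)
\]
for all six pairs of types. Define the partial isometries $W_{yx}=T_{yx}f(T_{yx}^*T_{yx})$ and the projections $Q_x=W_{xx}^*W_{xx}$. Then
\begin{gather}
W_{yx}\simeq T_{yx}f(D_x)\simeq f(D'_y)T_{yx},\label{eq:W}\\
W_{yx}^*W_{yx}\simeq Q_x,\qquad W_{yx}W_{yx}^*\simeq W_{yy}W_{yy}^*.\label{eq:supp}
\end{gather}
We set
\[
H'_x=Q_x\mathcal L_x,\qquad U'_{yx}=W_{yy}^*W_{yx}Q_x,\qquad U'_{xy}=(U'_{yx})^*,\qquad V_x=Q_xI_x.
\]
These data are equivariant, and $U'_{xx}=Q_x$ is the identity of $H'_x$. By \eqref{eq:supp}, we have $U'_{xy}U'_{yx}\simeq Q_x$ and $U'_{yx}U'_{xy}\simeq Q_y$. For the inner triangle, \eqref{eq:W} and \eqref{eq:gain} give
\begin{align*}
W_{zy}W_{yy}^*W_{yx}&\simeq T_{zy}T_{yy}^*\,f(D'_y)^2\,T_{yx}f(D_x)\simeq T_{zy}T_{yy}^*\,T_{yx}f(D_x)^3\\
&\simeq T_{zx}\,T_{yx}^*T_{yx}\,f(D_x)^3\simeq T_{zx}D_xf(D_x)^3=T_{zx}f(D_x)\simeq W_{zx}.
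\end{align*}
Multiplying by $W_{zz}^*$ on the left and by $Q_x$ on the right, we get $U'_{zy}U'_{yx}\simeq U'_{zx}$.

It remains to compare $U'$ with $U$. Since $|f(s)-s|\le C(s-s^2)$ on $[0,1]$, \eqref{eq:idem} gives $f(D_x)\approx D_x\approx I_xI_x^*$. By \eqref{eq:old} and \eqref{eq:W}, we get $W_{yx}\approx J_yU_{yx}I_x^*$. Hence $Q_x\approx I_xI_x^*$, $V_x\approx I_x$ and $U'_{yx}\approx I_yU_{yx}I_x^*$. It follows that $V_x^*V_x\approx1$ and $U'_{yx}V_x\approx V_yU_{yx}$.

\smallskip
{\em Step 2.} Let $a$ be a vertex of type $0$ or $4$, and identify the complex of its inner neighbours with $Y$. Take $o$ and $\gamma_v$ from Lemma~\ref{lem:cone}. For $h\in\Sp_8(\FF_p)$, a candidate for the extension is
\[
H'_a=H'_{ho},\qquad U'_{hv,a}=\text{the $U'$-holonomy along }h\gamma_v,\qquad V_a=V_{ho}U_{ho,a}.
\]
There are two kinds of errors to bound in $2$-norm.
\begin{itemize}
\item[-] The first kind are $U'_{hw,hv}U'_{hv,a}-U'_{hw,a}$ and the failure of $U'_{hv,a}$ to be unitary. Moving across the disc of Lemma~\ref{lem:cone}, or cancelling along $h\gamma_v$, bounds each of them by a sum of at most $C$ terms $\|U'_{hr,hr'}U'_{hr',hr''}-U'_{hr,hr''}\|_2$. Here $\{r,r',r''\}$ is a simplex of $Y$ that does not depend on $h$.
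\item[-] The second kind are $U'_{hv,a}V_a-V_{hv}U_{hv,a}$ and $V_a^*V_a-1$. The former is bounded by the sum, over the edges $rr'$ of $h\gamma_v$, of $\|U'_{r'r}V_r-V_{r'}U_{r'r}\|_2+\|U_{r'r}U_{ra}-U_{r'a}\|_2$. The latter is bounded by $\|V_{ho}^*V_{ho}-1\|_2+\|U_{a,ho}U_{ho,a}-1\|_2$.
\end{itemize}
By Witt's theorem, a uniformly random $h$ takes any simplex of $Y$ to a uniformly random simplex of the same type. So, on average over $h$ and $a$, step 1 bounds the mean squared errors of the first kind by $C\lambda\eta$, and those of the second kind by $C\eta$.

For one $a$ in each $\Gamma$-orbit, choose $h$ to minimize $\lambda^{-1}$ times the mean squared errors of the first kind plus the mean squared errors of the second kind. Extend these choices equivariantly, which is possible because $\Gamma$ acts freely. For $a=x_0$ and for $a=x_4$, the map $U'_{xa}$ is then unitary up to $\simeq$, and
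\[
U'_{yx}U'_{xa}\simeq U'_{ya},\qquad V_a^*V_a\approx1,\qquad U'_{xa}V_a\approx V_xU_{xa}.
\]

Finally, consider an edge $ab$ of type $\{0,4\}$. Its link is the complex of proper nonzero subspaces of $\FF_p^4$. For $v$ in the link, put $P(v)=U'_{bv}U'_{va}$. What we have just proved gives $P(x)\simeq P(y)$. Let $o$ be a random point of the link, independent of $x_1$. Choose uniformly a two-dimensional subspace containing both points. It forms a uniformly distributed flag with each of them, so $\EE\|P(o)-P(x_1)\|_2^2\le C\lambda\eta$. Choose the best $o$ for each orbit of edges, and set $U'_{ba}=P(o)$. Then $U'_{ba}\simeq U'_{bx}U'_{xa}$ for each inner type of $x$. This also shows that $U'_{ba}$ is unitary up to $\simeq$ and that $U'_{ba}V_a\approx V_bU_{ba}$. All edges and triangles of the chamber have now been treated.
\end{proof}

From now on, $p$ is so large that $Cp^{-1/2}\le\frac14$ in Proposition~\ref{prop:improve}, and constants are allowed to depend on $G$ and $S$.

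\begin{proof}[Proof of Theorem~\ref{thm:stab}]
For a vertex $x$ in the orbit of $v\in\Delta_0$, let $H_x$ be the set of pairs $[g,\xi]$ with $gv=x$ and $\xi\in L^2(N)$, modulo $[g\zeta,\xi]=[g,-\xi]$. For adjacent vertices $gv$ and $hw$, with $v,w\in\Delta_0$, put
\[
U^0_{gv,hw}[h,\xi]=[g,\phi(g^{-1}h)\xi].
\]
This is a connection of energy at most $C\delta^2$. Iterating Proposition~\ref{prop:improve} gives connections $U^n$ of energy at most $C4^{-n}\delta^2$. Let $V^n_x:H^0_x\to H^n_x$ be the composite of the maps produced along the way. There are finitely many orbits of chambers, so a bound on a mean is, up to a constant, a bound on each term. Summing a geometric series, we get
\begin{equation}\label{eq:sum}
\|(V^n_x)^*V^n_x-1\|_2\le C\delta,\qquad\|U^n_{xy}V^n_y-V^n_xU^0_{xy}\|_2\le C\delta
\end{equation}
for all $n$ and all edges $xy$.

Fix $v\in\Delta_0$, identify $H^0_v$ with $L^2(N)$, and write $V_n=V^n_v$. For each vertex in the orbit of $v$, fix a path from it to $v$, taking the trivial path for $v$ itself. For $g\in G$, let $\phi_n(g)$ be the composite of $g:H^n_v\to H^n_{gv}$ with the $U^n$-holonomy along the path from $gv$. Then $\phi_n(1)=1$ and $\phi_n(\zeta g)=-\phi_n(g)$. As $\Delta$ is simply connected and $E(U^n)\to0$,
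\begin{equation}\label{eq:lim}
\|\phi_n(g)^*\phi_n(h)-\phi_n(g^{-1}h)\|_2\longrightarrow0\qquad(g,h\in G).
\end{equation}
For $s\in S$, the map $\phi_0(s)$ is a fixed product $\phi(s_1)\cdots\phi(s_k)$ with $s_1\cdots s_k=s$. Since $S$ presents $G$, it is within $C\delta$ of $\phi(s)$. With \eqref{eq:sum}, this gives
\[
\|\phi_n(s)V_n-V_n\phi(s)\|_2\le C\delta.
\]

Let $\Theta(g)\in N$ be the weak$^*$ limit of $V_n^*\phi_n(g)V_n$ along a free ultrafilter. By \eqref{eq:lim}, $\Theta$ is positive definite. Its minimal dilation is a unitary representation $\pi$ on a module $K$, with a contraction $V:L^2(N)\to K$ such that $\Theta(g)=V^*\pi(g)V$. We have $\pi(\zeta)=-1$, and $\|V^*V-1\|_2\le C\delta$ by \eqref{eq:sum}. Finally,
\[
\|\pi(s)V-V\phi(s)\|_2^2=\tau(\Theta(1))-2\operatorname{Re}\tau(\phi(s)^*\Theta(s))+\tau(\phi(s)^*\Theta(1)\phi(s)).
\]
By \eqref{eq:lim}, this is the limit of $\|\phi_n(s)V_n-V_n\phi(s)\|_2^2$, and so is at most $C\delta^2$.
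\end{proof}

\section{Strategies and approximate representations}\label{sec:proof}

We return to the game, so that $x,y$ are again questions and $a,b$ answers. We first restate Theorem~\ref{thm:stab} for the algebra of the game.

\begin{proposition}\label{prop:game}
Suppose that self-adjoint contractions $E^x_a\in N$ satisfy the relations \eqref{eq:rel} up to $\delta$ in $2$-norm. Then there are a unital $*$-representation $\pi$ of $\cQ$ on a module $K$ and an isometry $V:L^2(N)\to K$ with $\|\pi(e^x_a)V-VE^x_a\|_2\le C\delta$ for all $x,a$.
\end{proposition}

\begin{proof}
For each $c\in\cQ$, fix a polynomial in the $e^x_a$ representing $c$, and let $c^\flat\in N$ be its value at the $E^x_a$. By Proposition~\ref{prop:algebra}, any fixed $*$-polynomial identity between elements of $\cQ$ follows algebraically from \eqref{eq:rel}. It therefore holds for the corresponding elements $c^\flat$ up to $C\delta$ in $2$-norm.

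In particular $\|(u_s^\flat)^*u_s^\flat-1\|_2\le C\delta$, so truncating singular values at $1$ gives a contraction $\phi'(s)$ within $C\delta$ of $u_s^\flat$. Put $\phi(1)=1$, $\phi(\zeta)=-1$, and for other $s\in S$,
\[
\phi(s)=\tfrac14\big(\phi'(s)-\phi'(\zeta s)+\phi'(s^{-1})^*-\phi'(\zeta s^{-1})^*\big).
\]
Then $\|\phi(s)-u_s^\flat\|_2\le C\delta$, and $\phi$ satisfies the hypotheses of Theorem~\ref{thm:stab} with $C\delta$ in place of $\delta$. Let $\pi_0,K_0,V_0$ be given by that theorem. Writing $m_{ij}$ for the matrix units of $M_2(\CC)^{\otimes3}=M_8(\CC)$, set
\[
K_1=\CC^8\otimes K_0,\qquad\pi_1=\mathrm{id}\otimes\pi_0,\qquad V_1=\sum_i|i\rangle\otimes V_0\,m_{1i}^\flat.
\]
Then $\|V_1\|\le C$ and $\|V_1^*V_1-1\|_2\le C\delta$. The bound $\|\pi_1(c)V_1-V_1c^\flat\|_2\le C\delta$ holds for $c=m_{jk}$ and for $c=u_s$. It therefore holds for any fixed polynomial in these elements, such as $e^x_a$.

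The partial isometry $V_2=V_1f_{1/2}(V_1^*V_1)$ satisfies $\|V_2-V_1\|_2\le C\delta$ and $\|1-V_2^*V_2\|_2\le C\delta$. To finish, let $K=K_1\oplus(L^2(M)\otimes L^2(N))$, with $\cQ$ acting on $L^2(M)$ by left multiplication, and let $V\xi=V_2\xi\oplus(1\otimes(1-V_2^*V_2)\xi)$.
\end{proof}

The state of a general strategy is not tracial on the players' algebras. We deal with this using the rounding method of Vidick \cite{Vidick}, in the form valid for all von Neumann algebras due to Marrakchi and de la Salle.

\begin{theorem}[\cite{MdlS}]\label{thm:core}
Let $\cN$ be a von Neumann algebra and let $\xi$ be a unit vector in the positive cone of its standard form $L^2(\cN)$. There are a von Neumann algebra $\cS\supset\cN$ with a faithful normal semifinite trace $\Tr$, and a projection $q\in\cS$, such that $\Tr(qnq)=\langle n\xi,\xi\rangle$ for $n\in\cN$, and
\[
\|uq-qu\|_2^2\le2\,\|u\xi-\xi u\|\qquad\text{for every unitary }u\in\cN.
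\]
\end{theorem}

(Here $\cS$ is the continuous core and $q=1_{(1,\infty)}(\xi)$. The bound is their form of Connes' inequality, $\|1_{(1,\infty)}(\xi)-1_{(1,\infty)}(\xi')\|_2^2\le\|\xi-\xi'\|\,\|\xi+\xi'\|$, for $\xi'=u\xi u^*$.)

We use it together with the following standard estimate.

\begin{lemma}\label{lem:sync}
Let $\cN\subset B(H)$, let $\psi\in H$ be a unit vector, and let $\xi\in L^2(\cN)$ be the positive vector inducing the same state on $\cN$. For symmetries $u\in\cN$ and $u'\in\cN'$, we have $\|u\xi-\xi u\|^2\le2\|u\psi-u'\psi\|^2$.
\end{lemma}

\begin{proof}
Put $r=\langle u\psi,u'\psi\rangle$, a real number. Transporting $u'$ by the partial isometry $n\psi\mapsto n\xi$ gives right multiplication by a self-adjoint contraction $c\in\cN$, with $r=\langle u\xi,\xi c\rangle$. The form $\langle n\xi,\xi n'\rangle$ on self-adjoint elements is symmetric and positive semidefinite, and $\langle c\xi,\xi c\rangle\le1$. So $\langle u\xi,\xi u\rangle\ge r^2$, and $\|u\xi-\xi u\|^2\le2(1-r^2)\le4(1-r)=2\|u\psi-u'\psi\|^2$.
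\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the game of Definition~\ref{def:game} and the factor $M$ of Section~\ref{sec:game}. The $e^x_a$ generate $M$ by Proposition~\ref{prop:algebra}. Let $(H,\psi,A,B)$ lose with probability at most $\eps\le1$, and put $\delta=\eps^{1/4}$. For every losing quadruple we have $\|A^x_aB^y_b\psi\|\le C\delta^2$. As the game is synchronous, it follows that
\begin{equation}\label{eq:win}
\|A^x_a\psi-B^x_a\psi\|\le C\delta^2,\qquad\|B^x_aB^y_b\psi\|\le C\delta^2\quad\text{for losing }(x,y,a,b).
\end{equation}
We first correct the measurements of each player, and then the state.

\smallskip
{\em The measurements.} Apply Theorem~\ref{thm:core} to $\cN=\cA'\supset\cB$ and the state induced by $\psi$. Let $N=q\cS q$, on which $\tau=\Tr$ is a tracial state. Lemma~\ref{lem:sync}, for $u=2B^x_a-1$ and $u'=2A^x_a-1$, gives
\[
\|B^x_aq-qB^x_a\|_2\le C\delta.
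\]
Moreover $\|nq\|_2=\|n\psi\|$ for $n\in\cN$. By \eqref{eq:win}, the elements $E^x_a=qB^x_aq$ therefore satisfy \eqref{eq:rel} up to $C\delta$. Let $\pi,V$ be given by Proposition~\ref{prop:game}, and put $\Phi(c)=V^*\pi(c)V\in N$. For $\sigma=2e^x_a-1$ and $u=2B^x_a-1$, we have
\[
\|\pi(\sigma)V-Vquq\|_2^2=1+\tau((quq)^2)-2\tau(\Phi(\sigma)\,quq)
\]
and $\tau((quq)^2)=1-\frac12\|uq-qu\|_2^2$. Hence
\begin{equation}\label{eq:corr}
\tau(\Phi(\sigma)\,quq)\ge1-C\delta^2.
\end{equation}

We now move $\Phi$ into $\cA$. The functional $\omega(c\otimes n)=\tau(\Phi(c^{\mathsf t})\,qnq)$ is a state on the algebraic tensor product $\cQ\otimes\cN$. Indeed, its value at $(\sum c_i\otimes n_i)^*(\sum c_j\otimes n_j)$ is the trace of the product of the positive matrices $\big(\Phi(c_j^{\mathsf t}(c_i^{\mathsf t})^*)\big)_{j,i}$ and $\big(qn_i^*n_jq\big)_{i,j}$. Both algebras are spanned by unitaries, so the GNS construction gives commuting bounded representations $\rho$ of $\cQ$ and $\rho'$ of $\cN$, with a cyclic vector $\Omega$.

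As $\Phi$ is unital, $\Omega$ and $\psi$ induce the same state on $\cN$. So $n\psi\mapsto\rho'(n)\Omega$, extended by zero on $(\cN\psi)^\perp$, is a partial isometry $W$ that intertwines the actions of $\cN$. Thus
\[
\Psi(c)=W^*\rho(c)W+\tr(c)(1-W^*W)
\]
defines a unital completely positive map from the enveloping $C^*$-algebra of $\cQ$ to $\cN'=\cA$. It satisfies $\langle\Psi(c)n\psi,\psi\rangle=\omega(c\otimes n)$.

By Kasparov's dilation and stabilization theorems \cite{Kasparov}, a unital completely positive map from a separable $C^*$-algebra to $\cA$ is the $|0\rangle\langle0|$ corner of a unital $*$-homomorphism to $\cA\vN B(\ell^2)$. Let $\pi_A$ be such a dilation of $\Psi$, acting on the first two factors of $H\otimes\ell^2\otimes\ell^2$, and put $\psi_0=\psi\otimes|0\rangle\otimes|0\rangle$. Since $\sigma^{\mathsf t}=\sigma$, \eqref{eq:corr} says that $\langle\pi_A(\sigma)\psi_0,u\psi_0\rangle\ge1-C\delta^2$. These two unit vectors are thus within $C\delta$ of each other. The same construction with the players exchanged gives $\pi_B$, with values in $\cB\vN\CC\vN B(\ell^2)$. It commutes with $\pi_A$. Setting $\tilde A^x_a=\pi_A(e^x_a)$ and $\tilde B^x_a=\pi_B(e^x_a)$ and using \eqref{eq:win}, we find that
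\begin{equation}\label{eq:close}
\tilde A^x_a\psi_0,\quad\tilde B^x_a\psi_0,\quad A^x_a\psi_0,\quad B^x_a\psi_0\quad\text{are within $C\delta$ of one another.}
\end{equation}

\smallskip
{\em The state.} Moving generators across one at a time, \eqref{eq:close} gives
\[
\|\pi_A(c)\psi_0-\pi_B(c^{\mathsf t})\psi_0\|\le C\delta
\]
for any fixed $c\in\cQ$. Let $\Lambda$ be the group of unitaries in $\cQ$ generated by the $X_k$, the $Z_k$ and the $u_g$. It spans $\cQ$. It contains $G$ with finite index, so it has property (T). The unitary representation $g\mapsto\pi_A(g)\pi_B((g^{-1})^{\mathsf t})$ of $\Lambda$ moves $\psi_0$ by at most $C\delta$ on a fixed finite generating set. If $\eps_0$ is small enough, it therefore has an invariant unit vector $\tilde\psi$ with $\|\tilde\psi-\psi_0\|\le C\delta$. By linearity,
\begin{equation}\label{eq:perfect}
\pi_A(c)\tilde\psi=\pi_B(c^{\mathsf t})\tilde\psi\qquad\text{for all }c\in\cQ.
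\end{equation}
If an operator $T$ commutes with $\pi_B(\cQ)$, then \eqref{eq:perfect}, applied to $c$ and to $c^*$, gives
\begin{equation}\label{eq:central}
\langle T\pi_A(c)\tilde\psi,\tilde\psi\rangle=\langle\pi_A(c)T\tilde\psi,\tilde\psi\rangle.
\end{equation}
In particular $c\mapsto\langle\pi_A(c)\tilde\psi,\tilde\psi\rangle$ is a tracial state, and it equals $\tr$ by Lemma~\ref{lem:trace}. So $\iota(c)=\pi_A(c)\tilde\psi$ extends to an isometry on $L^2(M)$. Assertion (1) follows from \eqref{eq:perfect}. For (2), note that $\iota(e^x_ae^y_b)=\tilde A^x_a\tilde B^y_b\tilde\psi$. Consecutive vectors in the list
\[
\tilde A^x_a\tilde B^y_b\tilde\psi,\qquad\tilde A^x_a\tilde B^y_b\psi_0,\qquad\tilde A^x_aB^y_b\psi_0=B^y_b\tilde A^x_a\psi_0,\qquad B^y_bA^x_a\psi_0
\]
are within $C\delta$ of each other, by the choice of $\tilde\psi$ and by \eqref{eq:close}.
\end{proof}

\begin{corollary}\label{cor:embed}
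Suppose that a strategy loses with probability at most $\eps_0$, and that $\cA\subset\cD\subset\cB'$ for a semifinite von Neumann algebra $\cD$. Then $M$ embeds unitally in $r(\cD\vN B(\ell^2))r$ for a nonzero projection $r$ of finite trace.
\end{corollary}

\begin{proof}
The state induced by $\tilde\psi$ on $\cD\vN B(\ell^2)$ has a density with respect to a faithful normal semifinite trace. By \eqref{eq:central}, this density commutes with $\pi_A(\cQ)$. Let $r$ be one of its nonzero spectral projections of finite trace. By Lemma~\ref{lem:trace}, the homomorphism $c\mapsto\pi_A(c)r$ preserves the normalized traces, so it extends to an embedding of $M$.
\end{proof}

For a strategy on a tensor product $H_A\otimes H_B$, we may take $\cD=B(H_A)\otimes1$, whose finite corners are matrix algebras. Every such strategy thus loses with probability more than $\eps_0$. This recovers the negative answer to Tsirelson's problem, first obtained in \cite{MIP}.

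\begin{remark}[Sharpness of the exponent]
The exponent in Theorem~\ref{thm:main} cannot exceed $\frac12$. Indeed, for a losing quadruple the left-hand side of (2) is $\|A^x_aB^y_b\psi\|$, and this is of order $\sqrt\eps$ for some quadruple if the ideal strategy is mixed, with weight $\eps$, with a deterministic one. The bound in Proposition~\ref{prop:game} is linear, and the only further loss of a square root is in Theorem~\ref{thm:core}. We do not know whether the exponent $\frac12$ holds for all strategies. We have not tried to make $p$, the number of questions, or the constants explicit.
\end{remark}

\end{document}
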